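\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\J}{\mathcal J}
\newcommand{\M}{\mathcal M}
\newcommand{\g}{\mathfrak g}
\newcommand{\eps}{\varepsilon}
\newcommand{\jap}{\langle\nabla\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title[Borel Summability for QCD on the Plane]{Borel Summability of the Axial-Gauge Feynman Rules for QCD on the Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Yang--Mills theory on $\R^2$, coupled to massive dynamical quarks, is determined by its Feynman diagrams. When the coupling is small compared with the quark mass, the correlation functions of color-neutral quark bilinears have infinite-volume and continuum limits and cluster exponentially. For a dense class of test functions, they are the Borel sums of their expansions in partial axial gauge. The proof trades complex coupling for complex mass and expands the quark determinant in strictly local, gauge-invariant terms.
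\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The axial-gauge Feynman rules for pure Yang--Mills theory on the plane consist of a single propagator. In partial axial gauge it is
\begin{equation}\label{pax}
\langle A^\alpha_x(x,y)A^\beta_x(x',y')\rangle=-\tfrac{\lambda}{2}\,\delta^{\alpha\beta}\,|y-y'|\,\delta(x-x').
\end{equation}
This kernel is indefinite and grows at infinity. Nguyen \cite{N1} proved that its diagrams nevertheless sum to the exact Wilson loop expectations of the heat-kernel lattice theory. The question behind that result, posed in \cite{N2}, is how perturbative gauge theory is related to the continuum limit of lattice gauge theory. Pure Yang--Mills theory in two dimensions is a limited test, because it has no local degrees of freedom. In physics, (\ref{pax}) and its light-cone version are used mainly for two-dimensional quantum chromodynamics (QCD), in which the gauge field interacts with quarks \cite{tH,BG}.

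We answer the question for this interacting theory at weak coupling, with all cutoffs removed and with a finite number of colors.

To state the results, let $G\subset SU(V)$ be a closed connected subgroup, with an invariant inner product on its Lie algebra $\g$. This allows quarks in any representation of any compact connected semisimple group. Fix the number $N_f$ of flavors. Let $U$ be the heat-kernel lattice gauge field on $a\Z^2$ with coupling $\lambda$, and let $D_U$ be the Wilson--Dirac operator in a rectangle $\Lambda$; Section \ref{S2} gives the definitions. Let $\J$ be the Banach space of continuous maps $J:\R^2\to\mathrm{End}(\C^2\otimes\C^{N_f})$ with finite norm $\|J\|=\sum_p\sup_p|J|$. Here $p$ runs over the unit squares of $\Z^2$, which we call \emph{cells}. For $k\ge1$ and $J_1,\dots,J_k\in\J$, put $J=\sum t_iJ_i$ and
\begin{equation}\label{defS}
S^{a,\Lambda}(\lambda)=\frac{\partial^k}{\partial t_1\cdots\partial t_k}\bigg|_{t=0}\log\frac{\E\det(D_U+m+J)}{\det(D_1+m+J)}.
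\end{equation}
Up to sign, this is the connected correlation function of the bilinears $\int\bar\psi J_i\psi$ for quarks of mass $m$, minus its free value. Its Taylor coefficient $S_n^{a,\Lambda}$ at $\lambda=0$ is, for $n\geq 1$, the sum of the connected Feynman diagrams with $n$ propagators (\ref{pax}). In the theorems, $a\to0$ through powers of two.

\begin{theorem}\label{T1}
There is $c>0$, depending only on $G$, its metric, $V$ and $N_f$, such that the following holds for $m>0$, $0<\lambda<cm^2$ and $J_1,\dots,J_k\in\J$. The limits
\[
S(\lambda)=\lim_{a\to0}\lim_{\Lambda\uparrow\R^2}S^{a,\Lambda}(\lambda),\qquad S_n=\lim_{a\to0}\lim_{\Lambda\uparrow\R^2}S_n^{a,\Lambda}
\]
exist. With $C$ independent of $\lambda$, $N$ and the $J_i$,
\[
\Big|S(\lambda)-\sum_{n<N}S_n\lambda^n\Big|\le C^{N+1}N!\,\lambda^N\prod_i\|J_i\|\qquad(N\ge0).
\]
If two of the $J_i$ have supports at distance $d$, then $|S(\lambda)|\le Ce^{-cmd}\prod_i\|J_i\|$.
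\end{theorem}

An asymptotic series need not determine a function. Our main result is that this one does. Call $J$ \emph{dilation analytic} if $s\mapsto J_s:=sJ(s\,\cdot)$ extends from $s>0$ to a holomorphic map $\{\re s>0\}\to\J$. Such functions are dense in $\J$.

\begin{theorem}\label{T2}
If $J_1,\dots,J_k$ are dilation analytic, then $\mathcal B(t)=\sum_nS_nt^n/n!$ converges near $0$ and continues analytically to a neighborhood of $[0,\infty)$, and
\[
S(\lambda)=\frac1\lambda\int_0^\infty e^{-t/\lambda}\mathcal B(t)\,dt\qquad(0<\lambda<cm^2).
\]
By continuity in the $J_i$, the Feynman diagrams therefore determine $S(\lambda)$ for all test functions.
\end{theorem}

The usual route to Borel summability is a cluster expansion about a massive Gaussian field. It is not available here, since the gauge field decorrelates only at the distance $\lambda^{-1/2}$, which diverges in the limit we want to control. Moreover, for complex $\lambda$ the holonomies are not unitary, and the basic bound on the quark propagator is lost.

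We therefore keep $\lambda$ positive and make $m$ complex. We write the logarithm of the determinant as a sum of strictly local gauge-invariant terms, and estimate their cumulants in two ways. A cluster expansion at the scale $\lambda^{-1/2}$ shows that they are very small. A continuation in $\lambda$, in a gauge chosen separately for each term, gives Taylor expansions of the correct factorial order but with very large constants. Interpolating between the two estimates gives the theorems.

\medskip
\noindent\textbf{Example.} A caricature, not used in the proofs, explains why we should expect Borel summability rather than the convergence found in \cite{N1}. A quark loop of size $r$ has a weight like $e^{-mr}$, and by the area law the gauge field contributes a factor like $e^{-\lambda r^2}$. That factor is entire in $\lambda$, but
\[
\int_0^\infty e^{-mr-\lambda r^2}dr\sim\frac1m\sum_n\frac{(2n)!}{n!}\Big(-\frac{\lambda}{m^2}\Big)^n
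\]
diverges like $n!$. The integral is the Borel sum of the series, and rotating $m$ is equivalent to rotating $\lambda$.

\medskip
\noindent\emph{Outline and relation to earlier work.} Section \ref{S2} defines the model and its Feynman rules. Section \ref{S3} constructs the local expansion and proves the two estimates. Section \ref{S4} combines them.

Borel summability is classical for $P(\phi)_2$ \cite{EMS}, for $\phi^4_3$ \cite{MS} and for the massive Gross--Neveu model \cite{FMRS}. We know of no earlier proof for a continuum nonabelian gauge theory with dynamical matter at finite rank. Among two-dimensional gauge theories with matter, abelian models were constructed in \cite{FS,BFS}, and a construction of $SU(2)$ QCD was sketched in \cite{KK}. The nonabelian Yang--Mills--Higgs measure on the torus was recently constructed in \cite{BCHZ}, for all couplings.

Several of our tools have precedents. The exchange of coupling for mass is Symanzik's scaling argument for the anharmonic oscillator \cite{Sim}. Random walk expansions in a background gauge field are due to Balaban \cite{Bal}. Lemma \ref{gauge} is a linear, nonunitary variant of Chevyrev's multiscale gauge fixing \cite{Che}. The spanning tree in Lemma \ref{moments} follows the idea of L\'evy's estimate by the maximal Amperean area \cite{L2}.

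\section{The Setup}\label{S2}

A lattice gauge field assigns to each pair of neighbors in $a\Z^2$ a parallel transport $U(x,x')=U(x',x)^{-1}$ from $x'$ to $x$. Gauge transformations act by $U^h(x,x')=h(x)^{-1}U(x,x')h(x')$. A field on a rectangle is in \emph{complete axial gauge} if it is trivial on vertical edges and on the bottom side. We always reach this gauge by the transformation equal to $1$ at the lower left corner.

Let $\mathsf k_t$ be the density of Brownian motion on $G$ at time $t$ with respect to normalized Haar measure. On every lattice rectangle, the Yang--Mills measure $\PP$ has density $\prod_f\mathsf k_{\lambda a^2}(U_{\partial f})$, where $f$ runs over plaquettes. We use three standard facts \cite{Dri,L1}.

\begin{enumerate}
\item[(Y1)] In the gauge in which a given spanning tree is trivial, the plaquette holonomies are independent. Hence gauge-invariant functions of the links in disjoint rectangles are independent. The holonomy around a rectangle of area $A$ has density $\mathsf k_{\lambda A}$.

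\item[(Y2)] Cut a rectangle into squares $B$ of side $\ell$. The links on their sides have density $\prod_B\mathsf k_{\lambda\ell^2}(U_{\partial B})$. Given these links, the interiors are independent. The field in $B$, put in complete axial gauge, then has the Yang--Mills law conditioned on $U_{\partial B}$.

\item[(Y3)] Let $W$ be a $\g$-valued Brownian sheet on $[0,1]^2$, and solve the Stratonovich equation
\[
d_x\Gamma(x,y)=-z\,d_xW(x,y)\circ\Gamma(x,y),\qquad\Gamma(0,y)=1.
\]
Let $U^z$ have trivial vertical transports and horizontal transports $\Gamma(x',y)\Gamma(x,y)^{-1}$. For real $z$, its restriction to any of our lattices is the Yang--Mills field with $\lambda=z^2$ in complete axial gauge.
\end{enumerate}

The Wilson--Dirac operator acts on functions with values in $\C^2\otimes\C^{N_f}\otimes V$ by
\[
D_U\psi(x)=\frac1a\sum_{i=1,2}\sum_\pm\frac{1\mp\sigma_i}{2}\big(\psi(x)-U(x,x\pm ae_i)\psi(x\pm ae_i)\big),
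\]
where $\sigma_1,\sigma_2$ are Pauli matrices. In a region, $D_U$ means the compression to functions supported there. For unitary $U$ we have $\re\langle\psi,D_U\psi\rangle=\frac a2\|\nabla_U\psi\|^2\ge0$. Thus, when $\re\mu>\sup|J|$,
\begin{equation}\label{accr}
\|(D_U+\mu+J)^{-1}\|\le(\re\mu-\sup|J|)^{-1}.
\end{equation}

\subsection{Feynman rules}
Expand $\det(D_U+m+J)$ over permutations and decompose them into cycles. The result is a finite linear combination of products of Wilson loops. Its Feynman series is obtained by writing each link as a path-ordered exponential and applying the Wick rule with (\ref{pax}). The lattice therefore regularizes only the quark lines. By \cite[Theorems 1 and 2]{N1}, the Feynman series of a product of Wilson loops is entire in $\lambda$ and equals its expectation under $\PP$ for $\lambda>0$. Taking the logarithm selects the connected diagrams, which justifies our description of $S_n^{a,\Lambda}$. It gives no information uniform in $a$ or $\Lambda$.

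\subsection{Scaling and conventions}
Relabeling the lattice shows that, for $s>0$,
\begin{equation}\label{scale}
S^{a,\Lambda}(\lambda;m,J_i)=S^{a/s,\Lambda/s}(s^2\lambda;sm,(J_i)_s).
\end{equation}
Through Proposition \ref{unif}, we allow complex $m$ and use units in which
\begin{equation}\label{units}
M\le|m|\le2M,\qquad|\arg m|\le\pi/3,\qquad0<\lambda\le\lambda_0.
\end{equation}
The source $J$ in the determinant satisfies $\sup|J|\le\delta$. We choose first $M$ large, then $\delta$ small, then $\lambda_0<1$ small. The spacing is $a=2^{-j_0}$ or $a=2^{-j_0}/3$, with $j_0\ge0$. The second family is needed only to prove scale covariance of the limit.

Constants $C,c$ do not depend on $a,\Lambda,m,J$ or $\lambda$. They may depend on $M$ and, except in Lemmas \ref{gauge} and \ref{local}, on $\delta$. We put $\eps=C_0/M$, with $C_0$ a large absolute constant. We write $\|\cdot\|_p$ for Schatten norms and $\|Y\|_{\psi_1}=\inf\{b:\E e^{|Y|/b}\le2\}$.

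\section{A Local Expansion of the Quark Determinant}\label{S3}

\subsection{Words}
For $b\in\Z^2$, let $\chi_b(x)=\prod_i\cos\frac\pi2(x_i-b_i)$ on $b+[-1,1]^2$ and $\chi_b=0$ elsewhere, so that $\sum\chi_b^2=1$. Let $\Sigma_b=b+[-2,2]^2$. Reflection in the sides of $\Sigma_b$ gives a torus of side $8$ with a folding map onto $\Sigma_b$. Pull back $U$ and $J$ by this map, and let $\Omega$ be the preimage of $\Lambda$. For $M\le|\mu|\le4M$ and $|\arg\mu|\le\pi/3$, let $R_b$ be the inverse of $D_U+\mu+J$ in $\Omega$. The \emph{letters} at $b$ are the operators
\[
P_b=\chi_bR_b\chi_b,\qquad P_b'=-[D_U,\chi_b]R_b\chi_b,\qquad P''_b=M^{-1}\chi_b^2(D_U+J),
\]
the last being used only when $a\ge1/3$. They are gauge covariant, have kernels supported in $\Sigma_b\times\Sigma_b$, and depend only on the data in $\Sigma_b$. For unitary $U$ they have norm at most $\eps$, by (\ref{accr}). Since $(D_U+\mu+J)\sum P_b=1-\sum P'_b$,
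\begin{equation}\label{walk}
(D_U+\mu+J)^{-1}=\Big(\sum_bP_b\Big)\sum_{n\ge0}\Big(\sum_bP'_b\Big)^n.
\end{equation}
Letters of \emph{depth} $j\le j_0$ are defined in the same way after magnifying the plane by $2^j$. This multiplies $a$ by $2^j$, $\lambda$ by $4^{-j}$, and $\mu$ and the values of $J$ by $2^{-j}$.

Let $f(\mu)$ be the branch of $\log[\det(D_U+\mu+J)/\det(D_1+\mu+J)]$ that vanishes at infinity. Integrating by parts along the ray through $m$ gives
\[
f(m)=-\int_m^\infty(\mu-m)^2\Tr\big[(D_U+\mu+J)^{-3}-(D_1+\mu+J)^{-3}\big]d\mu.
\]
On $2^j\le\mu/m\le2^{j+1}$, for $0\le j\le j_0$, insert (\ref{walk}) at depth $j$. On the rest of the ray, magnify by $2^{j_0}$ and expand in powers of $D_U+J=M\sum P_b''$. The constant term cancels. We obtain
\begin{equation}\label{words}
f(m)=\sum_\omega v_\omega,\qquad v_\omega=\int\big(T_\omega(U)-T_\omega(1)\big)\,d\rho_\omega(\mu),\qquad T_\omega=\Tr(O_1\cdots O_n),
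\end{equation}
where the measures $\rho_\omega$ have total variation at most $C$.

Here a \emph{word} $\omega=(O_1,\dots,O_n)$ has length $|\omega|=n$ and letters of a common depth $j(\omega)$. The squares of cyclically consecutive letters meet. Either $n\ge3$ and the letters are of type $P$ or $P'$, or $j(\omega)=j_0$ and they are all of type $P''$, hence of bounded rank. At most $243^n$ words of length $n$ and given depth start at a given point. For fixed $a$ and $\Lambda$, the sum converges absolutely and uniformly in $U$.

\subsection{Deterministic estimates}
An interval is \emph{admissible} if it is an edge of $a\Z$ or a dyadic interval with length in $[2^{-j_0},1]$. Write $U_{I,y}$ for the transport along $I\times\{y\}$.

\begin{definition}
A $GL(V)$-valued field on a rectangle of cells is \emph{small} if it is trivial on vertical edges and
\begin{equation}\label{small}
|U_{I,y}-1|\le\delta|I|^{3/8},\qquad|U_{I,y'}-U_{I,y}|\le\delta(|I||I'|)^{3/8}
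\end{equation}
for all admissible $I$, all lattice heights $y$ and all admissible $I'=[y,y']$.
\end{definition}

A lattice interval of length at most $1$ is a union of admissible ones, boundedly many of each length. So (\ref{small}) holds for all such intervals with $C\delta$ in place of $\delta$. Smallness is preserved by magnification.

\begin{lemma}[Change of gauge]\label{gauge}
If $U$ is small, there is $h$ with $|h-1|\le C\delta$ such that $|U^h_e-1|\le C\delta|e|^{3/4}$ for every horizontal or vertical lattice segment $e$ lying over an admissible interval. The value of $h$ at a dyadic point is unchanged when the lattice is refined.
\end{lemma}

\begin{proof}
Put $h=1$ on $\Z^2$. To extend $h$ from $2^{-j}\Z^2$ to the next lattice, first set
\[
h(x_t)=(1-t)U(x_t,x)h(x)+tU(x_t,x')h(x')
\]
at each new point $x_t=(1-t)x+tx'$ of an old horizontal edge. Then interpolate linearly along vertical lines. Here $t=1/2$, except for a last subdivision into thirds when $a=2^{-j_0}/3$.

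Let $d_j$ be the largest defect $|h(x')-U(x',x)h(x)|$ of an edge at level $j$, and suppose inductively that $|h|\le2$. A piece of an old horizontal edge inherits at most half of the old defect, parallel transported. On the other new edges the same holds, up to averaging and up to differences of horizontal transports at neighboring heights. By (\ref{small}),
\[
d_{j+1}\le(\tfrac12+C\delta)d_j+C\delta2^{-3j/4},
\]
and $\sup|h-1|$ increases by at most $C\delta2^{-3j/8}$. Hence $|h-1|\le C\delta$ and $d_j\le C\delta2^{-3j/4}$. This proves the claim for the edges of each level.

Any other segment of length $2^{-j}$ can be moved to an edge of level $j$ by transverse admissible steps $I'$, with boundedly many of each length $|I'|\le2^{-j}$. Each step sweeps out a rectangle whose transverse sides are edges of some level. It therefore changes $U_e^h$ by $O(\delta|I'|^{3/4}+\delta(2^{-j}|I'|)^{3/8})$. These errors sum to $O(\delta2^{-3j/4})$.
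\end{proof}

For a $G$-valued field on a rectangle $\Pi$, let $\nu(\Pi)$ be the least power of two $\nu\ge1$ such that
\[
|U_{\partial(I\times I')}-1|\le\delta^2(\nu^2|I||I'|)^{3/8}
\]
whenever $I\times I'\subset\Pi$ has admissible sides of length at most $1/\nu$.

\begin{lemma}[Bounds on letters]\label{local}
Let $O$ be a letter of depth $0$ at $b$.
\begin{enumerate}
\item[(i)] If $U$ is small on $\Sigma_b$, then $O$ is defined, $\|O\|\le\eps$ and $\|O\|_3\le C$.
\item[(ii)] If $U$ is $G$-valued, then $\|O\|_3^3\le C\nu(\Sigma_b)^2$.
\item[(iii)] Suppose that one family of transports restricts to a small field on each of our lattices, in a rectangle inside $\Lambda$ containing a fixed word $\omega$. Then $T_\omega$ converges as $j_0\to\infty$, with the same limit for both families of lattices.
\end{enumerate}
\end{lemma}

\begin{proof}
The bounds for $P''$ are immediate, so we study $R_b$. Use the norm $\|\psi\|^2=a^2\sum|\psi(x)|^2$ on the torus. Let $\jap$ be the Fourier multiplier $(1+|\xi|^2)^{1/2}$, and let $H^s$ be the corresponding Sobolev spaces. Uniformly in $a$, indicators of rectangles are bounded multipliers on $H^{\pm3/8}$, and restriction to a lattice line is bounded from $H^{5/8}$ to $L^2$ of the line.

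(i) Let $R^0$ be the inverse of $D_1+\mu$ in $\Omega$, extended by zero. We claim that
\begin{equation}\label{free}
\|R^0\|_{H^{-3/8}\to H^{3/8}}\le C.
\end{equation}
Let $\psi=R^0\phi$ and $E=\|\psi\|_{H^{3/8}}\|\phi\|_{H^{-3/8}}$. Taking the real part of $\langle\psi,\phi\rangle$ gives $a\|\nabla\psi\|^2\le2E$. On the whole torus, $(D_1+\mu)\psi=1_\Omega\phi+g$, where $g=1_{\Omega^c}D_1\psi$ is supported on boundedly many lines. By the restriction bound,
\[
\|g\|_{H^{-5/8}}\le Ca^{1/2}\|\nabla\psi\|\le CE^{1/2}.
\]
The symbol of $D_1$ is normal, and its eigenvalues have nonnegative real part and modulus at least $c|\xi|$. So the symbol of $(D_1+\mu)^{-1}$ is bounded by $C/(1+|\xi|)$. Thus $\|\psi\|_{H^{3/8}}\le C\|\phi\|_{H^{-3/8}}+CE^{1/2}$, which proves (\ref{free}).

Next pass to the gauge of Lemma \ref{gauge}, and fold $h$ along with $U$. We claim that
\begin{equation}\label{pert}
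\|D_{U^h}-D_1+J\|_{H^{3/8}\to H^{-3/8}}\le C\delta.
\end{equation}
Up to lattice shifts and spin matrices, $D_{U^h}-D_1$ is a sum of four multiplication operators $A=(U^h_{\mathrm{link}}-1)/a$, one for each direction. When a segment $e$ is subdivided once, $U_e^h-1$ is additive up to $O(\delta^2|e|^{3/2})$. Summing over successive subdivisions gives
\begin{equation}\label{sew}
\Big|a\sum_{\text{links in }e}A-(U_e^h-1)\Big|\le C\delta^2|e|^{3/2}.
\end{equation}
Let $E_j$ average over half-open dyadic squares of side $2^{-j}$, with $E_{-1}=0$ and $E_{j_0+1}=1$. By (\ref{sew}), $\sup|E_jA|\le C\delta2^{j/4}$. The functions $\phi_j=(E_j-E_{j-1})\phi$ satisfy $\|\phi_j\|\le C2^{-3j/8}\|\phi\|_{H^{3/8}}$. Since
\begin{equation}\label{haar}
\langle\phi,A\psi\rangle=\sum_{i,j}\langle\phi_i,(E_{\max(i,j)}A)\psi_j\rangle
\end{equation}
and $\sum2^{\max(i,j)/4-3(i+j)/8}<\infty$, we get (\ref{pert}).

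The Neumann series now gives $h^{-1}R_bh=\jap^{-3/8}B\jap^{-3/8}$ with $\|B\|\le C$, and $\|h^{-1}R_bh-R^0\|\le C\delta$. We have $\|R^0\|\le2/M$ and $\|\jap^{-3/8}\|_6\le C$. This proves (i) for small $\delta$.

(ii) Write $\nu=\nu(\Sigma_b)$. If $\nu>2^{j_0}$, the rank of $O$ is at most $C\nu^2$, and we are done. Otherwise apply (\ref{walk}) on the torus at depth $\log_2\nu$ to $R'=(D_U+\nu M)^{-1}$. Folding preserves the condition defining $\nu$. So on each of the $O(\nu^2)$ magnified squares, the field is small in complete axial gauge. By (i) and the bounded overlap of the squares, $\|R'\|_3^3\le C\nu^2\nu^{-3}$. The identity $R_b=R'+R'(\nu M-\mu-J)R_b$ and (\ref{accr}) give $\|R_b\|_3\le C\nu\|R'\|_3$, as required.

(iii) We may assume depth $0$, and $\Omega$ is now the whole torus. The functions $h$ agree at dyadic points and are uniformly H\"older, so they converge uniformly. Consider the average of $A$ over a fixed dyadic square. By (\ref{sew}), it is within $O(2^{-l/2})$ of a transverse average of finitely many terms $U_e^h-1$ with $|e|=2^{-l}$. These terms converge and are equicontinuous in the transverse coordinate. Hence each $E_jA$ converges. By (\ref{haar}), so does each Fourier matrix element of the operator in (\ref{pert}).

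The symbol of $\jap^{3/4}R^0$ converges pointwise and is $O((1+|\xi|)^{-1/4})$. So in Fourier space this operator converges in norm to a compact one. Each term of the Neumann series for $B$ therefore converges in norm. Regarding lattice functions as step functions, we conclude that $h^{-1}R_bh$ converges in $\|\cdot\|_3$. The other factors, $h^{\pm1}$, $\chi_b$ and $[D_U,\chi_b]$, are bounded and converge strongly together with their adjoints. Thus the traces converge. None of these limits depends on the family of lattices.
\end{proof}

\subsection{Complex coupling}
The transports in (Y3) are almost surely entire in $z$, since their Taylor coefficients are iterated Stratonovich integrals whose $L^2$ norms decay faster than any exponential. Let $[W]$ be the least $t\ge1$ such that
\[
|U^z_{I,y'}-U^z_{I,y}|\le(|I||I'|)^{3/8}
\]
for all $|z|\le1/t$ and all intervals $I$ and $I'=[y,y']$ that are admissible for one of our lattices. Note that $[\Ad_gW]=[W]$ for $g\in G$.

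Given a sheet $W_p$ for each cell of a rectangle, we define the \emph{glued field} $U^z$ as follows. It is trivial on vertical edges. In the coordinates of the cell $p$, the transport from its left side to $(x,y)$ is $\beta_p(x)\Gamma_p(x,y)$. Here $\beta_p(x)$ is the product of the $\Gamma_{p'}(x,1)$ over the cells below $p$, with the lowest on the left. For independent sheets and real $z$, this is the Yang--Mills field in complete axial gauge.

\begin{lemma}\label{sheet}
We have $\PP([W]>t)\le Ce^{-ct^2}$. On a rectangle of height $n$, the glued field is small on every lattice if $n|z|\max_p[W_p]\le c$.
\end{lemma}

\begin{proof}
The transports at heights $y$ and $y'$ solve linear equations whose driving Brownian motions differ by an independent one of variance $|I'|$ per unit time. The Burkholder and Gronwall inequalities give
\[
\|U^z_{I,y'}-U^z_{I,y}\|_{L^q}\le C|z|(q|I||I'|)^{1/2}\qquad(q\ge2,\ q|z|^2\le1).
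\]
By subharmonicity, the supremum of the $q$th power over $|z|\le1/t$ is at most three times its mean over $|z|=2/t$. For $q\ge16$, the sum of $(|I||I'|)^{q/8}$ over all pairs is bounded. Thus $\PP([W]>t)\le(C\sqrt q/t)^q$, and we take $q=ct^2$.

By the Schwarz lemma, the field of one cell satisfies the second bound in (\ref{small}) with $|z|[W]$ in place of $\delta$. Telescoping from $y=0$ gives the first bound, up to a constant. Multiplying at most $n$ such transports proves the last claim.
\end{proof}

\begin{lemma}[Size of a word]\label{size}
We have $\|v_\omega\|_{\psi_1}\le C(2\eps)^{|\omega|}4^{-j(\omega)}\lambda$. The same bound holds for $T_\omega(U)-T_\omega(1)$, and both remain true for $\sup|J|\le2^{j(\omega)}\delta$.
\end{lemma}

\begin{proof}
After magnification we may assume depth $0$. Put $n=|\omega|$. The word lies in a square $\Pi$ of side at most $Cn$, on which we use the glued field. Let $t=\max_p[W_p]$, so that $\|t^2\|_{\psi_1}\le Cn^2$.

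On the disk $|z|\le c/(nt)$, the function $T_\omega(U^z)$ is holomorphic and bounded by $C\eps^n$, by Lemmas \ref{local}(i) and \ref{sheet}. Its derivative at $0$ is a linear combination of traces of elements of $\g\subset\mathfrak{su}(V)$, so it vanishes. If $\sqrt\lambda$ lies in the disk, the Schwarz lemma bounds $|T_\omega(U)-T_\omega(1)|$ by $C\eps^nn^2t^2\lambda$. Otherwise $1\le Cn^2t^2\lambda$, and Lemma \ref{local}(ii) gives the bound $C\eps^n\nu^2$, where $\nu=\nu(\Pi)$. In both cases,
\[
|T_\omega(U)-T_\omega(1)|\le C\eps^n\big(n^2t^2\lambda+\nu^2-1\big).
\]
By (Y1), the Gaussian tail of Brownian motion on $G$, and a union bound over rectangles,
\[
\PP(\nu>2^i)\le Cn^24^i\sum_{l,l'\ge0}2^{l+l'}\exp\big(-c\,4^i2^{(l+l')/4}/\lambda\big)\le Cn^2e^{-c'4^i/\lambda}.
\]
Hence $\|\nu^2-1\|_{\psi_1}\le Cn^2\lambda$, and the lemma follows.
\end{proof}

The next lemma is the source of the factor $N!$. What matters is that $K+N$ appears in it to the first power.

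\begin{lemma}[Expansion of moments]\label{moments}
Let $\omega_1,\dots,\omega_n$ be words of total length $K$, with arbitrary depths and positions. Each may have its own $J$ and $\Lambda$. Put $\M(\lambda)=\E\prod_iv_{\omega_i}$. There are numbers $\M_r$ such that, for $N\ge0$ and $\lambda\le c/(K+N)$,
\begin{equation}\label{mom}
\Big|\M(\lambda)-\sum_{r<N}\M_r\lambda^r\Big|\le C^K\big(C(K+N)\lambda\big)^N.
\end{equation}
For fixed words and sufficiently large $\Lambda$, each $\M_r$ converges as $j_0\to\infty$, with the same limit for both families of lattices.
\end{lemma}

\begin{proof}
By (\ref{words}), it suffices to treat $\E\Phi$, where $\Phi=\prod T_{\omega_i}$ and the parameters $\mu$ are fixed. Put $H=K+N$ and $z=\sqrt\lambda$.

\emph{Step 1: coarse and fine variables.} Work in a large rectangle of cells. Let $u=(u_e)$ be the transports along unit edges, and let $u_p$ be the clockwise holonomy around $p$, based at its lower left corner. Put $g_p(z)=\Gamma_p(1,1)$. By (Y2) and (Y3), the field modulo gauge can be generated as follows. Take independent sheets $W_p$. Choose any spanning tree of unit edges and give its links independent Haar values. Determine the remaining links by
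\begin{equation}\label{constraint}
u_p=g_p(z).
\end{equation}
In its own complete axial gauge, the field in $p$ is the one generated by $W_p$. The law of $(u,W)$ does not depend on the tree. Indeed, $u$ has density $\prod\mathsf k_\lambda(u_p)$, and given $u$ the sheets are independent and conditioned on (\ref{constraint}). Gauge transformations on $\Z^2$ act on $u$ as usual, and conjugate $W_p$ by their value at the corner of $p$.

\emph{Step 2: expansion in the fine variables.} Number the letters $O_1,\dots,O_K$, and let $l^+$ be the cyclic successor of $l$ in its word. Let $\Pi_l^0$ be the smallest rectangle of cells containing the square of $O_l$. Let $\Pi_l$ be the smallest rectangle containing $\Pi^0_l\cup\Pi^0_{l^+}$. These rectangles have bounded size. On $\Pi_l^0$, let $\theta_l$ be multiplication by the transport to its lower left corner, going first down and then left. Extend $\theta_l^{\pm1}$ by zero.

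Replacing every $O_l$ by $\theta_lO_l\theta_{l^+}^{-1}$ does not change $\Phi$. Under a gauge transformation, the new operator is multiplied only by the values at two corners. Passing to complete axial gauge on $\Pi_l$ therefore gives
\[
\theta_lO_l\theta_{l^+}^{-1}=u_l'\,\widetilde O_l(z)\,u_l''.
\]
Here $\widetilde O_l(z)$ is the same operator evaluated on the field glued from sheets $\Ad_{u_{l,p}}W_p$, $p\subset\Pi_l$. The matrices $u_l',u_l'',u_{l,p}$ are products of boundedly many $u_e^{\pm1}$.

Now regard $u$ as an arbitrary $G$-valued configuration, and expand each $\widetilde O_l(z)$ in $z$ with $u$ fixed. Let $t$ be the maximum of $[W_p]$ over the at most $CK$ cells of $\bigcup\Pi_l$. By Lemmas \ref{local}(i) and \ref{sheet}, $\widetilde O_l$ is holomorphic with $\|\widetilde O_l\|_3\le C$ on $|z|\le c/t$. Cauchy's estimate gives
\begin{equation}\label{Phi}
\Phi=\sum_{q\in\Z_{\ge0}^K}z^{|q|}\Phi_q(u,W),\qquad\sup_u|\Phi_q|\le C^K(C_1t)^{|q|},
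\end{equation}
where the equality holds when $C_1|z|t<1$. Each $\Phi_q$ is gauge invariant. It is a polynomial in the entries of the $u_e^{\pm1}$, with degrees at most $n_e$ in the edge $e$, where
\begin{equation}\label{deg}
\textstyle\sum_en_e\le C(K+|q|).
\end{equation}
Indeed, each conjugation by $u_{l,p}$ in the glued field comes with a positive power of $z$.

Let $\Phi_<$ be the part of (\ref{Phi}) with $|q|<2N$. There are at most $2^{K+r}$ indices with $|q|=r$. Considering separately the cases $4C_1zt\le1$ and $4C_1zt>1$, we find
\[
|\Phi-\Phi_<|\le(C^K+|\Phi|)(4C_1zt)^{2N}.
\]
Lemma \ref{size} and H\"older's inequality give $\E|\Phi|^2\le C^K$ for $\lambda K\le1$. Lemma \ref{sheet} gives $\E t^{2r}\le(CH)^r$ for $r\le2N$. Thus
\begin{equation}\label{trunc}
\E|\Phi-\Phi_<|\le C^K(CH\lambda)^N.
\end{equation}

\emph{Step 3: a gauge for each term.} Fix $q$. Give the edge dual to $e$ the length $n_e$, and let $d(p)$ be the dual distance from $p$ to the exterior face. One can reach the exterior along the row of $p$ or along its column. So $d(p)^2$ is at most the total length of that row times the total length of that column. Summing gives
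\begin{equation}\label{iso}
\sum_pd(p)^2\le\Big(\sum_en_e\Big)^2.
\end{equation}
Choose a dual spanning tree of shortest paths to the exterior. The edges it does not cross form a spanning tree. By gauge invariance, we may set $u=1$ on that tree when computing $\E\Phi_q$.

Orient each remaining edge clockwise around the cell whose dual path begins by crossing it. By (\ref{constraint}), its link is the product of $g_p$ for that cell and the links of the children of the cell in the dual tree, in an order determined by their positions. By induction, there is a single ordering of the cells such that every $u_e$ is the ordered product of the $g_p$ whose dual paths cross $e$. This defines $u(z)$ for complex $z$.

Let $\mathcal V=\C\oplus V\oplus V^*$, and let $\pi=\bigotimes_e\mathcal V^{\otimes n_e}$, a representation of the group of configurations $u$. The common ordering gives $\pi(u(z))=\prod_p\pi_p(g_p(z))$, where $\pi_p$ acts diagonally on $d(p)$ of the factors $\mathcal V$. The generators of $\pi_p$ have norm at most $Cd(p)$. So It\^o's formula gives $\E|\pi_p(g_p(z))w|^2\le e^{C|z|^2d(p)^2}|w|^2$ for every vector $w$. By independence, (\ref{deg}) and (\ref{iso}),
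\begin{equation}\label{HS}
\E\|\pi(u(z))\|_2^2\le\dim\pi\cdot e^{C|z|^2(K+|q|)^2},\qquad\dim\pi\le C^{K+|q|}.
\end{equation}
The function $\Phi_q$ is a combination of matrix coefficients of $\pi$. By Schur orthogonality, we can write $\Phi_q(u,W)=\Tr(B_q(W)\pi(u))$ with $\|B_q\|_2\le(\dim\pi)^{1/2}\sup_u|\Phi_q|$.

It follows that $z^{|q|}\E\Phi_q$ extends to an entire function of $z$. It is even, by the symmetry $W\mapsto-W$. By (\ref{Phi}), (\ref{HS}) and Cauchy--Schwarz, the resulting extension of $\E\Phi_<$ is bounded by $C^H$ for complex $|\lambda|\le1/H$. For $\lambda\le1/(2H)$, it therefore differs from its Taylor polynomial of degree less than $N$ by at most $C^H(H\lambda)^N$. Together with (\ref{trunc}), this proves (\ref{mom}). The coefficients are independent of $N$ by uniqueness of asymptotic expansions.

\emph{Step 4: convergence.} Use one glued field for all lattices. Outside an event of probability $O(e^{-c'/\lambda})$ it is small, with constants depending on the words. There $\Phi$ converges, by Lemma \ref{local}(iii). Since $\E|\Phi|^2$ is bounded, any two limit points of $\E\Phi$ differ by $O(e^{-c'/2\lambda})$. As (\ref{mom}) is uniform in $a$, its coefficients converge.
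\end{proof}

\subsection{The cluster expansion}

\begin{lemma}[Absence of zeros]\label{cluster}
Let $\Pi$ be a rectangle of cells, and let $Y=\sum t_\omega(v_\omega-\E v_\omega)$, summed over the words whose squares lie in $\Pi$. If
\[
|t_\omega|\le\lambda^{-1/4}e^{2|\omega|+j(\omega)/3},
\]
then $\E e^Y\ne0$. Its holomorphic logarithm vanishing at $t=0$ is bounded by the area $|\Pi|$.
\end{lemma}

\begin{proof}
Let $\eta$ be a small absolute constant. Choose $\tau\geq1$ such that $\sup|\mathsf k_t-1|\le\eta$ for $t\ge\tau$, and an integer $\ell>4$ with $\tau\le\lambda\ell^2\le4\tau$. Cover $\Pi$ by a rectangle made of at most $|\Pi|$ closed \emph{blocks} of side $\ell$. Blocks are adjacent if they touch. Define $\PP_0$ by
\[
d\PP=\prod_B\mathsf k_{\lambda\ell^2}(U_{\partial B})\,d\PP_0.
\]
By (Y2), $\PP_0$ is generated by independent variables, one for each side and one for each interior of a block.

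Write $Y=\sum_XY_X$, where $Y_X$ collects the words whose squares meet exactly the blocks in $X$. Such a set $X$ is connected, and its words have $|\omega|\ge|X|/4$.

Group the words in $Y_X$ of length $n$ and depth $j$ into at most $243^n$ translation classes. A class has at most $C|X|\ell^24^j$ members. It splits into $Cn^2$ families, each consisting of words in disjoint rectangles. These are independent under $\PP$, by (Y1). A sum of $r$ independent centered variables of $\psi_1$ norm at most $b$ has $\psi_1$ norm at most $Cb\sqrt r$. So Lemma \ref{size} gives
\[
\|Y_X\|_{\psi_1(\PP)}\le C|X|^{1/2}\,\ell\lambda^{3/4}\sum_je^{j/3}2^{-j}\sum_{n\ge|X|/4}n^2(486e^2\eps)^n.
\]
Here $\ell\lambda^{3/4}\le2\tau^{1/2}\lambda^{1/4}$. On the smallest rectangle containing $X$, the marginals satisfy $d\PP_0/d\PP\le2^{|X|^2}$. By Jensen's inequality, passing to $\PP_0$ increases the norm by a factor of at most $|X|^2+1$. Taking $M$ large and then $\lambda_0$ small, we obtain
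\[
\|Y_X\|_{\psi_1(\PP_0)}\le\eta^{2|X|}.
\]

Choose an absolute constant $A_0$ such that $\sum_{X\ni B}A_0^{-|X|}\le1/2$, the sum being over connected sets, and put $p_X=A_0^{|X|}$. For small $\eta$ we have $\|e^{Y_X}-1\|_{L^{p_X}(\PP_0)}\le\eta^{|X|}$. Finner's inequality \cite{Fin} states that $\E_0\prod|f_X|\le\prod\|f_X\|_{L^{p_X}}$ on a product space, provided that for each coordinate the numbers $1/p_X$ of the functions depending on it sum to at most $1$. Our exponents satisfy this condition.

Now expand
\[
\E e^Y=\E_0\prod_X\big(1+(e^{Y_X}-1)\big)\prod_B\big(1+(\mathsf k_{\lambda\ell^2}(U_{\partial B})-1)\big).
\]
Each term factors over the connected components $\gamma$ of its support. The total activity of $\gamma$ has modulus at most
\[
\eta^{|\gamma|/2}\prod_{X\subset\gamma\text{ connected}}(1+\eta^{|X|/2})^2\le(2\sqrt\eta)^{|\gamma|}.
\]
By the Koteck\'y--Preiss theorem \cite{KP}, a gas of nontouching connected sets with such activities has a nonzero partition function when $\eta$ is small. Its logarithm is holomorphic in the activities and bounded by the number of blocks.
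\end{proof}

\section{Proofs of the Main Theorems}\label{S4}

The following lemma combines a good bound on a function with a poor bound on its Taylor remainders.

\begin{lemma}[Interpolation]\label{interp}
Let $A\ge1$, and let $H\ge1$ be an integer. Suppose that $|F|\le e^{-H}$ on $(0,1/(AH)]$, and that for all $N\geq0$
\[
\Big|F(\lambda)-\sum_{r<N}F_r\lambda^r\Big|\le e^{AH}\big(A(H+N)\lambda\big)^N\qquad\text{if }0<\lambda\le\frac1{A(H+N)}.
\]
Then, with $C$ depending only on $A$, we have $|F_r|\le Ce^{-H/2}(C(H+r))^r$, and for $\lambda\le1/(AH)$,
\begin{equation}\label{good}
\Big|F(\lambda)-\sum_{r<N}F_r\lambda^r\Big|\le Ce^{-H/2}\big(C(H+N)\lambda\big)^N.
\end{equation}
\end{lemma}

\begin{proof}
Letting $\lambda\to0$ gives $|F_r|\le e^{AH}(A(H+r))^r$. This suffices for $r\ge H$, since then $e^{AH}\le e^{-H}e^{(A+1)r}$.

Let $Q(\lambda)=\sum_{r<H}F_r\lambda^r$ and $\rho=e^{-A-1}/(2AH)$. On $(0,\rho]$ we have $|F-Q|\le e^{-H}(\lambda/\rho)^H$, and hence $|Q|\le2e^{-H}$. On the disk $|\lambda|\le\rho$ we have $|Q|\le2e^{AH}$. In this disk slit along $[0,\rho]$, the harmonic measure of the slit tends to $1$ as $\lambda/\rho\to0$. The two-constants theorem therefore gives $|Q|\le2e^{-H/2}$ for $|\lambda|\le c\rho$, with $c=c(A)$. Cauchy's estimate now bounds $F_r$ for $r<H$.

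Suppose $\lambda\le c'/(H+N)$, with $c'$ small. For $N\ge H$, (\ref{good}) follows from the hypothesis. For $N<H$, it follows by adding $F-Q$ to the tail of $Q$. For larger $\lambda$, estimate $F$ and each $F_r\lambda^r$ separately.
\end{proof}

\begin{proposition}\label{unif}
Under (\ref{units}), the function $S^{a,\Lambda}$ is defined, and
\[
\Big|S^{a,\Lambda}(\lambda)-\sum_{r<N}S_r^{a,\Lambda}\lambda^r\Big|\le C^{N+1}N!\,\lambda^N\prod_i\|J_i\|
\]
uniformly in $a$, $\Lambda$ and $m$. If two supports are at distance $d$, then $|S^{a,\Lambda}|\le Ce^{-cd}\prod\|J_i\|$. As $\Lambda\uparrow\R^2$, both $S^{a,\Lambda}$ and $S_r^{a,\Lambda}$ have limits $S^a$ and $S^a_r$. As $j_0\to\infty$, each $S_r^a$ converges, with the same limit for both families of lattices.
\end{proposition}

\begin{proof}
Let $\kappa$ denote the joint cumulant. For a rectangle of cells $\Pi$ and integers $1\le n\le K$ and $L\ge0$, define the finite sum
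\[
\mathcal F_{\Pi,n,K,L}(J)=\frac1{n!}\sum\kappa(v_{\omega_1},\dots,v_{\omega_n}).
\]
It runs over the tuples of total length $K$ and total depth $L$ for which $\Pi$ is the smallest rectangle of cells containing all their squares.

If the union of these squares has a disconnected projection on one of the axes, the cumulant vanishes by (Y1). So $\mathcal F$ vanishes unless the sides of $\Pi$ are at most $CK$. It depends on $J$ and $\Lambda$ only through their restrictions to $\Pi$. Let $F=F_{\Pi,n,K,L}$ be its derivative in $t_1,\dots,t_k$, as in (\ref{defS}). Put $w_\Pi=\prod_i\sup_\Pi|J_i|$. For given $K$, the sum over the relevant rectangles satisfies
\begin{equation}\label{wsum}
\sum_\Pi w_\Pi\le CK^4\prod_i\|J_i\|.
\end{equation}

\emph{The good bound.} Apply Lemma \ref{cluster} with $t_\omega=\zeta_1\zeta_2^{|\omega|}\zeta_3^{j(\omega)}$. For $n\ge2$, the coefficient of $\zeta_1^n\zeta_2^K\zeta_3^L$ in $\log\E e^Y$ is $\sum_{\Pi'\subset\Pi}\mathcal F_{\Pi',n,K,L}$. We isolate $\Pi$ by inclusion--exclusion over its four sides. Cauchy's estimate, first in $\zeta$ and then in $J$, gives
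\begin{equation}\label{Fsmall}
|F|\le Cw_\Pi\,\lambda^{n/4}e^{-K-L/3}.
\end{equation}
For $n=1$, there are at most $C|\Pi|4^L243^K$ words. Lemma \ref{size} bounds $\mathcal F$ by $C|\Pi|(486\eps)^K\lambda$ on the larger ball $\sup|J|\le2^L\delta$. Differentiating in $J$ gains a factor $2^{-L}$, so (\ref{Fsmall}) holds in this case too.

Take a rectangle containing all words with $v_\omega\not\equiv0$, and set $\zeta=(1,1,1)$. By (\ref{words}), the expectation in (\ref{defS}) is nonzero for small $t$, and
\begin{equation}\label{sumF}
S^{a,\Lambda}=\sum_{\Pi,n,K,L}F_{\Pi,n,K,L}.
\end{equation}
By (\ref{wsum}) and (\ref{Fsmall}), this series has a summable majorant independent of $a$ and $\Lambda$. Each term is eventually independent of $\Lambda$, so $S^a$ exists. A term vanishes unless $\Pi$ meets all the supports, which forces $K\ge cd$. This proves the clustering bound.

\emph{The poor bound.} Put $H=\lceil K+L/3+(n/4)\log K\rceil$. The sum defining $\mathcal F$ has at most $C^{K+L}K^{2n}$ terms. Each cumulant is a linear combination of products of moments, with coefficients of total modulus at most $n^n$. A product of moments is itself a moment covered by Lemma \ref{moments}: translate the groups of words far apart, together with their $J$ and $\Lambda$, and use (Y1). Thus $F/(Cw_\Pi)$ satisfies the remainder hypothesis of Lemma \ref{interp} for some fixed $A\ge1/\lambda_0$. By (\ref{Fsmall}), $|F|\le Cw_\Pi e^{-H}$ whenever $\lambda\le1/K$, so the other hypothesis holds as well.

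\emph{Summation.} Lemma \ref{interp} bounds the coefficients $F_r$, and it bounds the remainders for $\lambda\le1/(AH)$. For larger $\lambda$ we estimate each term separately. If $\lambda\le1/K$, then $|F|\le Cw_\Pi e^{-H}(AH\lambda)^N$. If $\lambda>1/K$, we use (\ref{Fsmall}) and $1\le(K\lambda)^N$. Hence, for all $\lambda\le\lambda_0$,
\[
\Big|F-\sum_{r<N}F_r\lambda^r\Big|\le C^{N+1}w_\Pi\lambda^N\big(e^{-H/2}(H+N)^N+e^{-K-L/3}K^N\big).
\]
At most $CH^3$ triples $(n,K,L)$ give the same $H$. By (\ref{wsum}), the sum of the right side is at most $C^{N+1}N!\lambda^N\prod\|J_i\|$.

Uniqueness of Taylor coefficients shows that $S_r^{a,\Lambda}=\sum F_r$. This sum also has a majorant independent of $a$ and $\Lambda$. Each $F_r$ is eventually independent of $\Lambda$. Once $j_0>L$, it involves a fixed finite set of words, so it converges by Lemma \ref{moments}. Dominated convergence completes the proof.
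\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
We return to arbitrary units, fix $m>0$, and take $c\le\lambda_0/(4M^2)$. By (\ref{scale}), rescaling by a power of two brings any mass in the sector into the range (\ref{units}). So the coefficients $S_n(m,J_i)$ exist.

We first show that
\begin{equation}\label{hom}
S_n(sm,(J_i)_s)=s^{-2n}S_n(m,J_i)\qquad(|\arg s|<\pi/3).
\end{equation}
For $s=2$ this follows from (\ref{scale}). For $s=3$ it follows from (\ref{scale}) and the agreement of the limits along the two families of lattices. It therefore holds on the dense subgroup $2^\Z3^\Z$ of $(0,\infty)$. The left side is holomorphic in $s$, being a locally bounded limit of holomorphic functions. This proves (\ref{hom}).

Fix $0<\lambda<cm^2$, and consider
\[
\Psi_a(s)=S^a(\lambda;sm,(J_i)_s)\quad\text{on}\quad\mathcal D=\{|\arg s|<\pi/3,\ \lambda<c|s|^2m^2\}.
\]
Write $s=2^ls'$ with $l\in\Z$ and $M\le|s'|m\le2M$. The norms $\|(J_i)_{s'}\|$ are uniformly bounded, and $4^{-l}\lambda\le\lambda_0$. By (\ref{scale}) and Proposition \ref{unif}, $\Psi_a$ is holomorphic near any given compact subset of $\mathcal D$ once $a$ is small, and there
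\[
\Big|\Psi_a(s)-\sum_{n<N}S^a_n(sm,(J_i)_s)\lambda^n\Big|\le C^{N+1}N!\,|\lambda/s^2|^N.
\]
The constant depends on $m$ and the $J_i$, but not on $a$, $s$ or $N$.

By Montel's theorem, the $\Psi_a$ form a normal family. Let $\Psi$ be a limit point, regarded as a function of $w=\lambda/s^2$. It is holomorphic for $|\arg w|<2\pi/3$ and $0<|w|<cm^2$. By (\ref{hom}), it satisfies
\[
\Big|\Psi(w)-\sum_{n<N}S_nw^n\Big|\le C^{N+1}N!\,|w|^N.
\]
The Nevanlinna--Sokal theorem \cite{Sok} applies to any holomorphic function with these bounds on a disk $\{\re(1/w)>1/\rho\}$. It states that the Borel transform $\mathcal B$ continues to a neighborhood of $[0,\infty)$, and that the function equals $w^{-1}\int_0^\infty e^{-t/w}\mathcal B(t)\,dt$ on the disk. We take $\rho=cm^2$. All limit points then coincide, so $\Psi_a$ converges. Setting $s=1$ proves that $S(\lambda)$ exists and equals the Borel sum.
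\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
The functions $P(x)e^{-\sqrt{1+|x|^2}}$, with $P$ a matrix polynomial, are dilation analytic. They are dense in $\J$. Indeed, a continuous functional on $\J$ is a matrix-valued measure $\sigma$ with bounded mass in each cell. If it annihilates these functions, then all moments of $e^{-\sqrt{1+|x|^2}}\sigma$ vanish. The Fourier transform of that measure is analytic, so $\sigma=0$.

By Proposition \ref{unif} with $N=0$, the multilinear forms $S^a(\lambda)$ are bounded uniformly in small $a$. We have just shown that they converge on a dense set, so they converge everywhere. The other assertions follow from the proposition by rescaling and passing to the limit, after decreasing $c$ if necessary.
\end{proof}

\begin{remark}
No counterterm depending on the fields is needed. The only ultraviolet divergence visible in (\ref{words}) is in the constants $\E v_\omega$, which contribute $O(\lambda)$ per unit area at each depth. This vacuum energy disappears when we differentiate in $J$.
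\end{remark}

\begin{remark}
The theorems concern heavy quarks and correlations of bilinears. We do not prove that the series diverges, although the example in the introduction suggests it. We also do not address rotation invariance of the limit, or Borel summability for an individual test function that is not dilation analytic.
\end{remark}

\end{document}
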